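\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\CE}{\mathsf{CE}}
\newcommand{\Ger}{\mathsf{Ger}}
\newcommand{\BV}{\mathsf{BV}}
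\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Graphs}{\mathsf{Graphs}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\title[Quantum projective spaces and Kontsevich's conjecture]{Convergence of the canonical quantization of quadratic Poisson structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kontsevich's canonical quantization of any quadratic Poisson structure on $\bC^n$ is gauge equivalent to a convergent star product. This is his 2001 conjecture, in the form stated by Matviichuk, Pym and Schedler, who proved it for cycle-free deformations of toric log symplectic structures. The convergence is uniform in the bracket, so quantization gives an analytic isomorphism between the germs of the spaces of quadratic brackets and of quadratic algebras. As a consequence we compare the deformations of $q$-symmetric algebras with those of their Poisson limits, in every dimension and corank.
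\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formal and analytic quantum projective spaces}

A basic problem in non-commutative geometry is to turn a Poisson structure on projective space into an actual graded algebra. Kontsevich's formality theorem \cite{K03} solves it formally. To a quadratic Poisson bivector $\sigma$ on $\bC^n$ it attaches a flat deformation of the polynomial ring over $\bC[\![\hbar]\!]$, the \emph{canonical quantization}, with relations
\begin{equation}\label{eq:rels}
x_ix_j-x_jx_i=\sum_{k,l}c_{ij}^{kl}\,x_kx_l,\qquad c_{ij}^{kl}=c_{ij}^{lk}.
\end{equation}
The coefficients are power series in $\hbar$, given by sums over graphs whose number grows factorially with the order. Kontsevich conjectured that they converge \cite[Conjecture 1]{K01}. Matviichuk, Pym and Schedler \cite[Section 7]{MPS} stated the conjecture up to isomorphism: the canonical quantization should be gauge equivalent to a star product for which the product of any two polynomials is a convergent series.

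In the cases known so far, convergence comes from computing the answer. For a toric bracket $\{x_i,x_j\}=\lambda_{ij}x_ix_j$, which we denote by $\sigma_\lambda$, Lindberg and Pym \cite{LP}, following ideas of Kontsevich \cite{K08}, used Hodge theory to identify the quantization with the $q$-symmetric algebra $\sA_q$. Its relations are $x_ix_j=q_{ij}x_jx_i$, with $q_{ij}=e^{\hbar\lambda_{ij}}$. In \cite{MPS}, the non-toric deformations of $\sA_q$ are shown to be unobstructed when $q$ is generic and $\lambda$ is normalized of corank one, which forces $n$ to be odd. The conjecture is deduced there for those deformations of $\sigma_\lambda$ whose smoothing diagram has no cycles.

\subsection{Main result}

We prove the conjecture with no hypothesis on the bracket. Let $\sL$ be the vector space of quadratic bivectors, which we also regard as the space of tensors $c$ in \eqref{eq:rels}. Let $\cP\subset\sL$ be the subscheme of Poisson bivectors.

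\begin{mainthm}[see Theorem \ref{thm:main}]\label{thm:A}
The canonical quantization of every quadratic Poisson structure on $\bC^n$ is gauge equivalent to a convergent star product. More precisely, there is a holomorphic map $c\colon(\cP,0)\to(\sL,0)$ such that, after a formal linear change of generators, the canonical quantization of any $\sigma\in\cP$ has the relations \eqref{eq:rels} with coefficients $c(\hbar\sigma)$.
\end{mainthm}

In particular, the relations converge for $|\hbar|\,\|\sigma\|<\epsilon_n$, where $\epsilon_n>0$ depends only on $n$.

\subsection{Application to $q$-symmetric algebras}

Let $\cQ\subset\sL$ be the subscheme on which the degree three part of the algebra \eqref{eq:rels} is locally free of rank $\binom{n+2}{3}$. Kontsevich's relations give an isomorphism between the formal completions of $\cP$ and $\cQ$ at zero \cite{K01}. Artin approximation then shows that \emph{some} analytic isomorphism exists (see \cite{Pym}), but not that it computes the canonical quantization.

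\begin{mainthm}[see Section \ref{sec:cons}]\label{thm:B}
The map $c$ is an isomorphism of analytic germs $(\cP,0)\cong(\cQ,0)$. Let $\lambda$ be an alternating matrix of any size and corank, and put $q_{ij}=e^{\hbar\lambda_{ij}}$. For all but countably many $\hbar\in\bC$, including all small $\hbar\neq0$, the germ of $\cQ$ at $\sA_q$ is isomorphic to the germ of $\cP$ at $\sigma_\lambda$.
\end{mainthm}

Thus the algebras of \cite{MPS} that lie near the polynomial ring, with or without cycles, are canonical quantizations. Unlike \cite{MPS}, we do not give closed formulae for the relations, or list the exceptional values of $\hbar$.

\subsection{An example}

We do not know whether the change of generators in Theorem \ref{thm:A} is ever needed. It can be omitted when there is enough symmetry.

\begin{mainthm}[see Section \ref{sec:cons}]\label{thm:C}
If $\sigma$ is fixed by a finite group acting irreducibly on $\bC^n$, then Kontsevich's relations converge in the original coordinates.
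\end{mainthm}

This applies to all the elliptic brackets of Feigin and Odesskii, since they are invariant under a finite Heisenberg group.

\subsection{The method}

We do not estimate Kontsevich's graphs. Instead we recover the algebra from its Hochschild cochains. These are modelled by the polyvector fields, with the Poisson differential and with higher products that depend on a Drinfeld associator but not on the bracket. For the Knizhnik--Zamolodchikov (KZ) associator we write such products as integrals over configurations on a line (Section \ref{sec:Ainf}). Our main estimate is that they grow at most exponentially (Section \ref{sec:bound}). This gives convergence for the KZ associator and its conjugate (Section \ref{sec:KZ}). Kontsevich's star product corresponds to a third associator, which we reach by a Birkhoff factorization (Section \ref{sec:final}).

The comparison with Hochschild cochains rests on theorems of Alm, Rossi, \v{S}evera and Willwacher, stated in Theorem \ref{thm:inputs}. Our products are close relatives of those of Alm \cite{Alm15}, but use a different regularization. Regularized integrals of the kind we use are treated in general in \cite{DPP}. The estimate uses a version of the weighted Hilbert inequality \cite{MV} and Gurvits's bound for permanents \cite{Gur}. The factorization was suggested by the twistor description of Hodge structures in \cite{Kap}.

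\section{Convergent deformations}

\subsection{Notation}\label{sec:notation}

Let $\sS=\bC[x_1,\dots,x_n]$, and let $\sT=\sS[\xi_1,\dots,\xi_n]$ be the algebra of polyvector fields. The variable $x_a$ has degree $0$ and \emph{weight} $1$, while $\xi_a=\partial/\partial x_a$ has degree $1$ and weight $-1$. The \emph{length} of a monomial is its total number of factors. The divergence is $\Delta=\sum_a\partial_{x_a}\partial_{\xi_a}$.

Throughout, $(R,\fm)$ is a quotient of a ring of convergent power series, and $\hR$ is its completion. We often use Artin's theorem \cite{Artin}: a solution in $\hR$ of a system of analytic equations is congruent, modulo any given power of $\fm$, to a solution in $R$.

A \emph{Poisson structure over $R$} is an element $\pi\in\sL\otimes\fm$ with $[\pi,\pi]=0$, and likewise over $\hR$. It is \emph{unimodular} if $\Delta\pi=0$. The main examples are $\hbar\sigma$ over $\bC\{\hbar\}$, and the tautological structure over the local ring of $\cP$ at zero.

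A \emph{deformation} is a weight-graded $\hR$-algebra $\sA$, free in each weight, with an identification $\sA/\fm\sA=\sS$. Two deformations are \emph{equivalent} if there is a graded isomorphism that is the identity modulo $\fm$. Write $\sA(\pi)$ for the canonical quantization of $\pi$. The weight zero part of the formality theorem says that $\pi\mapsto\sA(\pi)$ is a bijection from Poisson structures over $\hR$, modulo elements of $\GL_n(\hR)$ congruent to $1$, to equivalence classes of deformations.

Since $\sS$ is Koszul, every deformation has a presentation \eqref{eq:rels}. The algebra $\Ext_\sA(\hR,\hR)$ is free of finite rank, and the relations are the image of the dual of the product $\Ext^1\otimes\Ext^1\to\Ext^2$; see \cite{PP}.

\begin{definition}
A deformation is \emph{convergent} if, for some choice of generators lifting the $x_i$, the coefficients in \eqref{eq:rels} lie in $R$.
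\end{definition}

\subsection{Retracts}

\begin{lemma}\label{lem:retract}
Suppose that a deformation $\sA$ is a retract of a connected graded $\hR$-algebra $\sA'$. Suppose also that $\Ext_{\sA'}(\hR,\hR)\cong E\otimes_R\hR$ as graded algebras, where $E$ is a graded $R$-algebra that is free of finite rank. Then $\sA$ is convergent.
\end{lemma}

\begin{proof}
By functoriality, $\Ext_\sA(\hR,\hR)$ is the image of an idempotent graded algebra endomorphism $e$ of $E\otimes\hR$. Artin's theorem gives such an endomorphism $e'$ of $E$ with $e'\equiv e$ modulo $\fm$. The map $e\colon e'(E)\otimes\hR\to\Ext_\sA(\hR,\hR)$ is an algebra map between free modules and is bijective modulo $\fm$, so it is an isomorphism. Hence the relations of $\sA$ are defined over $R$ in some basis of generators. After a constant linear change, these generators lift the $x_i$.
\end{proof}

\section{Higher products on polyvector fields}\label{sec:Ainf}

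\subsection{Associahedra}

For $k\ge2$, let $K_k$ be the associahedron, viewed as the compactified space of configurations $p_1<\dots<p_k$ modulo translations and dilations. We normalize the \emph{gaps} $g_v=p_{v+1}-p_v$ so that the largest is $1$. Cut a configuration at its largest gap, and repeat on both sides. This produces a planar binary tree $T$ whose leaves are the points and whose nodes are the gaps. Write $v^+$ for the parent of $v$, and $u\preceq v$ if $u$ is $v$ or a descendant of $v$. Let $T^\circ$ be the set of non-root nodes. The ratios
\[
r_v=g_v/g_{v^+},\qquad v\in T^\circ,
\]
identify the closure of the set of configurations of type $T$ with the cube $[0,1]^{T^\circ}$. The cubes are glued along the faces $r_v=1$, and they all contain the equally spaced configuration. The faces $r_v=0$ make up the facets $K_{k-j+1}\times K_j$. These define an operad whose cellular chains are the operad $A_\infty$. If $v$ is the lowest common ancestor of leaves $i<j$, then
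\begin{equation}\label{eq:Pij}
p_j-p_i=g_v\,P_{ij}(r),
\end{equation}
where $P_{ij}$ is a polynomial with nonnegative coefficients and constant term $1$.

A \emph{log form} on $K_k$ is given on each cube by a polynomial in the $\log r_v$ and $d\log r_v$ with analytic coefficients, compatibly with the gluing. We restrict it to a face $r_v=0$ by setting $r_v$, $\log r_v$ and $d\log r_v$ to zero. We integrate it over a cube by integrating over $\prod_v[\epsilon_v,1]$ and taking the constant term, as a polynomial in the $\log\epsilon_v$, in the limit $\epsilon_v\to0$. Taking constant terms in the usual formulae shows that the theorems of Stokes and Fubini remain true. A closed log $1$-form has a primitive on each cube. These glue if we normalize them at the equally spaced configuration.

Let $\operatorname{ev}_v$ denote substitution of $r_v=0$. For analytic $f$, our integral over a cube is
\begin{equation}\label{eq:subtract}
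\int f\bigwedge_v d\log r_v=\pm\int_{[0,1]^{T^\circ}}\Big(\prod_v(1-\operatorname{ev}_v)f\Big)\prod_v\frac{dr_v}{r_v}.
\end{equation}

\subsection{Operadic connections}

Let $\ft_k$ be the completed Drinfeld--Kohno Lie algebra, with generators $t_{ij}$. Let $\ff_k$ be its direct sum with central generators $s_1,\dots,s_k$. These form operads of Lie algebras: inserting a set $J$ of points at $i$ sends
\[
t_{ij}\mapsto\sum_{a\in J}t_{aj},\qquad s_i\mapsto\sum_{a\in J}s_a+\sum_{a<b\in J}t_{ab}.
\]
Write $\CE$ for completed Chevalley--Eilenberg chains. The cycles in the exterior algebra on the generators form the Gerstenhaber and Batalin--Vilkovisky operads, and the inclusions $\Ger\subset\CE(\ft)$ and $\BV\subset\CE(\ff)$ are quasi-isomorphisms \cite{Tam,Sev}.

An \emph{operadic connection} is a sequence of flat $\ff_k$-valued log $1$-forms $\omega_k$ on $K_k$, whose restriction to each facet is the image of $\omega_{k-j+1}\oplus\omega_j$ under composition. By Stokes's theorem, the integrals $\int_{K_k}\exp(\omega_k)$ define an operad map $A_\infty\to\CE(\ff)$. The \emph{holonomy} of the connection is its regularized parallel transport along the interval $K_3$.

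\begin{lemma}\label{lem:holonomy}
Every Drinfeld associator $\Phi$ is the holonomy of a piecewise polynomial, $\ft$-valued operadic connection. Operadic connections with the same holonomy define homotopic maps $A_\infty\to\CE(\ff)$.
\end{lemma}

\begin{proof}
For existence, choose $\omega_3$ with holonomy $\Phi$ and proceed by induction. The connection on $\partial K_k$ is prescribed. It has trivial monodromy, by the pentagon equation if $k=4$ and by simple connectivity if $k>4$. So it has the form $dG\,G^{-1}$, and we extend $\log G$ to a piecewise polynomial function on $K_k$.

Now let $\omega,\omega'$ have the same holonomy. Each edge of $K_k$ is a copy of $K_3$, so the two connections have the same transport between any two vertices. Hence there is a unique gauge transformation $G_k$ from $\omega_k$ to $\omega'_k$, with log functions as coefficients, equal to $1$ at every vertex. By uniqueness, its restriction to a facet is the product of the commuting images of $G_{k-j+1}$ and $G_j$. Transforming $\omega_k$ by $\exp(s\log G_k)$ therefore gives an operadic connection over $\bC[s,ds]$. Its integrals are the required homotopy.
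\end{proof}

We write $m^\Phi\colon A_\infty\to\CE(\ft)$ for the map given by such a piecewise polynomial connection.

\subsection{The KZ products}

Let $\rho_i$ be the gap at the parent of the leaf $i$, that is, the distance from $p_i$ to its nearest neighbour. Put
\[
\omega_{ij}=d\log(p_i-p_j)\quad(i\ne j),\qquad\omega_{ii}=d\log\rho_i,\qquad\kappa=\pm\tfrac{1}{2\pi\sqrt{-1}}.
\]

\begin{lemma}\label{lem:KZ}
The forms $\kappa\big(\sum_{i<j}t_{ij}\omega_{ij}+\sum_is_i\omega_{ii}\big)$ are an operadic connection. For the two signs of $\kappa$, the holonomies are the KZ associator $\Phi_{\rm KZ}$ and its conjugate $\Phi_{\overline{\rm KZ}}$.
\end{lemma}

\begin{proof}
They are log forms by \eqref{eq:Pij}, and flat because the KZ connection is flat. On the face $r_v=0$, the set $J$ of leaves below $v$ collapses to a point, whose distance to its nearest neighbour is $\rho_J=g_{v^+}$. For $a,b\in J$, including $a=b$, the form $\omega_{ab}$ is the sum of the corresponding form on $K_{|J|}$ and $d\log g_v=d\log r_v+d\log\rho_J$. After restriction, the extra terms add up to the image of $s_J\,d\log\rho_J$. Every other $\omega_{ij}$ restricts to the corresponding form of the collapsed configuration. This is the required compatibility.

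On $K_3$, put $u=g_1/(g_1+g_2)$. The connection is $\kappa(t_{12}\,d\log u+t_{23}\,d\log(1-u))$ plus central multiples of $d\log(g_1+g_2)$ and the $d\log\rho_i$. These logarithms have regularized value zero at both ends, so they do not affect the holonomy. At the two ends, $u$ and $1-u$ agree to first order with the cube coordinates. We thus get Drinfeld's definition of the two associators.
\end{proof}

The $\omega_{ij}$ are closed, so the map $m^\kappa$ defined by this connection takes values in $\BV$. On $\sT^{\otimes k}$, put $\Delta_{ij}=\sum_a\partial^{(i)}_{x_a}\partial^{(j)}_{\xi_a}$. The operad $\BV$ acts on $\sT$ by $t_{ij}\mapsto\Delta_{ij}+\Delta_{ji}$ and $s_i\mapsto\Delta_{ii}$, followed by multiplication. We obtain products
\begin{equation}\label{eq:mk}
m^\kappa_k=\int_{K_k}\operatorname{mult}\circ\exp\Big(\kappa\sum_{i,j}\omega_{ij}\Delta_{ij}\Big)\colon\sT^{\otimes k}\to\sT,\qquad k\geq 2.
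\end{equation}
If $\pi$ is unimodular, then $d_\pi=[\pi,-]$ commutes with the action of $\BV$. In that case $(\sT\otimes\hR,d_\pi,m^\kappa)$ is an $A_\infty$-algebra.

\subsection{Comparison with Hochschild cochains}

Let $\Graphs$ be Kontsevich's operad of graphs with external and internal vertices \cite{K99}. It contains $\Ger$ as a quasi-isomorphic suboperad. A Poisson structure $\pi$ over $\hR$ gives an action of $\Graphs$ on $(\sT\otimes\hR,d_\pi)$, by placing $\pi$ at the internal vertices. So a map $m\colon A_\infty\to\Graphs$ defines an $A_\infty$-algebra $\sT(\pi,m)$. Let $m^{\rm K}$ be the restriction of Kontsevich's formality morphism for the little discs to configurations on a line.

Let $\GC$ be the graph complex, spanned by connected graphs with at least trivalent vertices. A degree zero cocycle $\gamma$ with $j$ loops has $j+1$ vertices. It defines an $L_\infty$-derivation of $\sT$, and so a $\GL_n$-equivariant vector field $X_\gamma$ on $\sL$, with coefficients of degree $j+1$, that preserves the ideal of $\cP$. It also defines a derivation of $\Graphs$. This derivation is the sum of insertion of $\gamma$ at the internal vertices and the commutator with $\gamma$, one of whose vertices is made external.

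Write $C(\sA)$ for the dg algebra of Hochschild cochains with the cup product. We use the following results.

\begin{theorem}\label{thm:inputs}
\begin{enumerate}
\item \textup{(Alm \cite{Alm11}, Willwacher \cite{W16}.)} There is a weight-preserving $A_\infty$-morphism $\sT(\pi,m^{\rm K})\to C(\sA(\pi))$ whose linear term is the Hochschild--Kostant--Rosenberg (HKR) map modulo $\fm$. It is given by Kontsevich's integrals, with the inputs on a horizontal line and $\pi$ at all the other points of the upper half-plane.
\item \textup{(\v{S}evera--Willwacher \cite{SW}.)} There is a zigzag of quasi-isomorphisms between $\Graphs$ and $\CE(\ft)$, equal to the identity on $\Ger$. Up to homotopy, it identifies $m^{\rm K}$ with $m^{\Phi_{\rm AT}}$, where $\Phi_{\rm AT}$ is the Alekseev--Torossian associator. For every $\Phi$, the map $m^\Phi$ is homotopic to the restriction of Tamarkin's formality morphism \cite{Tam} associated with $\Phi$.
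\item \textup{(Willwacher \cite{W15}.)} There is a graded isomorphism $H^0(\GC)\cong\mathfrak{grt}_1$ under which the action of $\GC$ on $\Graphs$ induces, up to homotopy, the Grothendieck--Teichm\"uller action on Tamarkin's morphisms, and hence on the $m^\Phi$.
\item \textup{(Rossi--Willwacher \cite{RW}.)} There are associators $\Phi^t$, with $\Phi^0=\Phi_{\rm KZ}$, $\Phi^{1/2}=\Phi_{\rm AT}$ and $\Phi^1=\Phi_{\overline{\rm KZ}}$, and elements $\tau_j\in\mathfrak{grt}_1$ of degrees $j=3,5,\dots$, such that
\[
\partial_t\Phi^t=\sum_j\big(t(1-t)\big)^{j-1}\tau_j\cdot\Phi^t.
\]
\end{enumerate}
\end{theorem}

Choose cocycles $\gamma_j$ representing the $\tau_j$. Let $\varphi_{s,t}$ be the formal flow on $\sL$, from time $t$ to time $s$, of
\begin{equation}\label{eq:flow}
\pm\sum_j\big(t(1-t)\big)^{j-1}X_{\gamma_j}.
\end{equation}
The sign is a matter of convention and is fixed in the next proof. Define
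\[
\sA_t(\pi)=\sA(\varphi_{1/2,t}\,\pi).
\]

\begin{proposition}\label{prop:model}
Let $t\in\{0,1\}$ and let $\pi$ be unimodular. For one sign of $\kappa$, there is a weight-preserving $A_\infty$-morphism $(\sT\otimes\hR,d_\pi,m^\kappa)\to C(\sA_t(\pi))$ whose linear term is HKR modulo $\fm$.
\end{proposition}

\begin{proof}
Let $m^t\colon A_\infty\to\Graphs$ be obtained from $m^{1/2}=m^{\rm K}$ by integrating the derivations $\sum_j(t(1-t))^{j-1}\gamma_j$. By parts (2)--(4) of Theorem \ref{thm:inputs}, $m^t$ corresponds to $m^{\Phi^t}$ up to homotopy.

In the action on $\sT\otimes\hR$, inserting $\gamma$ at internal vertices amounts to differentiating with respect to $\pi$ along $\pm X_\gamma$. The other part of the derivation is the commutator with a linear operator that vanishes modulo $\fm$. So, for the right sign in \eqref{eq:flow}, the algebras $\sT(\pi(t),m^t)$ along a trajectory $\pi(t)$ are all isomorphic. That is,
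\[
\sT(\pi,m^t)\cong\sT(\varphi_{1/2,t}\,\pi,m^{\rm K}).
\]

Since $A_\infty$ is cofibrant, $m^t$ is homotopic to a map $\bar m\colon A_\infty\to\Ger$. By Lemmas \ref{lem:holonomy} and \ref{lem:KZ}, $\bar m$ and $m^\kappa$ are homotopic in $\CE(\ff)$, and hence in $\BV$. Homotopic maps define $A_\infty$-structures related by an $A_\infty$-isomorphism whose linear term is the identity. Now compose these isomorphisms with the morphism of part (1). All the maps preserve weight, because they are given by graphs.
\end{proof}

\section{An exponential bound}\label{sec:bound}

The norm of a polynomial is the sum of the absolute values of its coefficients. The purpose of this section is to prove the following.

\begin{theorem}\label{thm:bound}
For every $D\geq0$ there is a constant $C=C(n,D)$ with the following property. If $a_1,\dots,a_k\in\sT$ are monomials whose lengths $d_i$ satisfy
\begin{equation}\label{eq:balanced}
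\Big|\sum_{i\le j}(d_i-2)\Big|\le D\qquad\text{for all }j,
\end{equation}
then $\|m^\kappa_k(a_1,\dots,a_k)\|\le C^k$.
\end{theorem}

Fix such monomials and a tree $T$. On the cube of $T$, the integrand in \eqref{eq:mk} is $f\bigwedge_vd\log r_v$. By \eqref{eq:Pij}, $f$ is a rational $\sT$-valued function, regular wherever no $P_{ij}$ vanishes. We shall evaluate $f$ at complex points $z\in\bC^{T^\circ}$, which give complex gaps $g_v$ and complex points $p_i$. From now on $\rho_i$ denotes the smallest modulus of a gap adjacent to $p_i$. The letter $C$ denotes varying constants that depend only on $n$ and $D$.

\subsection{A Cauchy matrix}

We say that a complex configuration with nonzero gaps is \emph{straight} if
\begin{equation}\label{eq:straight}
|p_j-p_i|\ge\tfrac12\sum_{i\le v<j}|g_v|\qquad\text{for all }i<j.
\end{equation}

\begin{lemma}\label{lem:cauchy}
For a straight configuration, the matrix $H_{ij}=\sqrt{\rho_i\rho_j}/(p_i-p_j)$, with zero diagonal, has operator norm at most an absolute constant $C_0\geq1$.
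\end{lemma}

\begin{proof}
Put $y_i=\sum_{v<i}|g_v|$, and choose a $1$-Lipschitz map $a\colon\mathbb{R}\to\bC$ with $a(y_i)=p_i$. Fix $\phi\in C_c^\infty(\bC)$ with $\phi(w)=1/w$ for $\frac12\le|w|\le1$. By the theorem of Coifman--McIntosh--Meyer \cite{CMM}, in the form given in \cite{CDM}, the kernel
\[
\mathcal{K}(y,y')=\frac1{y-y'}\,\phi\Big(\frac{a(y)-a(y')}{y-y'}\Big)
\]
defines an operator on $L^2(\mathbb{R})$ whose norm is bounded in terms of $\phi$ alone. We have $|\nabla\mathcal{K}|\le C|y-y'|^{-2}$, and \eqref{eq:straight} gives $\mathcal{K}(y_i,y_j)=1/(p_i-p_j)$.

Let $I_i$ be the interval of length $\rho_i/2$ centred at $y_i$. Compress the operator to the normalized indicator functions of these disjoint intervals. The resulting matrix, and hence its off-diagonal part, has bounded norm. Its off-diagonal entries are
\[
\tfrac12H_{ij}+O(F_{ij}+F_{ji}),\qquad F_{ij}=\rho_i^{3/2}\rho_j^{1/2}\,|y_i-y_j|^{-2}.
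\]
For a vector $(b_j)$, put $h=\sum_j|b_j|\rho_j^{-1/2}1_{I_j}$. Then $\sum_{j\ne i}F_{ij}|b_j|\le C\rho_i^{1/2}\inf_{I_i}Mh$, where $M$ is the Hardy--Littlewood maximal operator. Since $M$ is bounded on $L^2$, the matrix $F$ has bounded norm as well.
\end{proof}

\subsection{The integrand}

\begin{lemma}\label{lem:integrand}
If $0<|z_v|\le1$ for all $v$ and the corresponding configuration is straight, then
\[
\|f(z)\|\le C^k\prod_v|z_v|^{-(2D+5)}.
\]
\end{lemma}

\begin{proof}
Put $\tilde\partial^{(i)}=\rho_i^{-1/2}\partial^{(i)}$, and define $\tilde\Delta_{ij}$ accordingly. At the point $z$, the exponent in \eqref{eq:mk} is
\[
\kappa\sum_{i\ne j}H_{ij}\,(dp_i-dp_j)\,\tilde\Delta_{ij}+\kappa\sum_i\theta_i\,(dp_i-dp_{i'})\,\tilde\Delta_{ii},
\]
where $i'=i\pm1$ and $|\theta_i|=1$. View its exponential as an element of the free graded commutative algebra on the $dp_i$ and the $\tilde\partial^{(i)}$. We claim that its norm is at most $C^k$.

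The norm is submultiplicative and the terms of the exponent commute, so we may treat them separately. The second sum has $2nk$ terms of square zero, which contribute a factor at most $2^{2nk}$. The first sum consists of $2n$ expressions $\pm\kappa\sum H_{ij}u_iv_j$, of two kinds.
\begin{itemize}
\item The elements $u_i=dp_i\,\tilde\partial^{(i)}_{x_a}$ and $v_j=\tilde\partial^{(j)}_{\xi_a}$ are odd. The exponential has at most $4^k$ coefficients. Up to powers of $\kappa$ they are minors of $H$, so each is at most $C_0^k$.
\item The elements $u_i=\tilde\partial^{(i)}_{x_a}$ and $v_j=dp_j\,\tilde\partial^{(j)}_{\xi_a}$ are even, and $v_j^2=0$. The exponential has at most $8^k$ coefficients. Up to powers of $\kappa$, each is the coefficient of a monomial $u^\alpha$ in $\prod_{j\in J}\sum_iH_{ij}u_i$, for some set $J$. Take $|u_i|=1$ when $\alpha_i>0$, and $u_i=0$ otherwise. Then $\sum|u_i|^2\le|J|$, so the product has modulus at most $C_0^{|J|}$ by the inequality of arithmetic and geometric means. Cauchy's estimate gives the same bound for the coefficient.
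\end{itemize}
This proves the claim.

Fix the endpoints of the root gap at $0$ and $1$. The wedge product of the remaining $k-2$ forms $dp_i$ is $\pm\prod_vg_v\bigwedge_vd\log r_v$. Consider a monomial of the exponential that contributes to $f$, and let $e_i\le d_i$ be its number of derivatives on $a_i$. Since $d_i\le2D+2$, differentiation produces a numerical factor at most $C^k$. It remains to bound
\begin{equation}\label{eq:scales}
\frac{\prod_v|g_v|}{\prod_i\rho_i}\cdot\prod_i\rho_i^{-(e_i-2)/2}.
\end{equation}
Every node has two children, so $\prod_i\rho_i\cdot\prod_{v\in T^\circ}|g_{v^+}|=\prod_v|g_v|^2$. Hence the first factor of \eqref{eq:scales} is $\prod_v|z_v|^{-1}$.

For the second factor, note that $\sum e_i=2(k-2)$, so $\sum(d_i-e_i)\le D+4$. By \eqref{eq:balanced}, all partial sums of the $e_i-2$ are at most $2D+4$ in absolute value. The walk that visits the leaves in order and ends at the root uses each edge of $T$ at most twice. Therefore
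\[
\sum_{i<k}|\log\rho_i-\log\rho_{i+1}|+|\log\rho_k|\le2\sum_v\big|\log|z_v|\big|.
\]
Summation by parts now bounds the second factor by $\prod_v|z_v|^{-(2D+4)}$.
\end{proof}

\subsection{The subtractions}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
There are at most $4^k$ trees. By \eqref{eq:subtract}, it therefore suffices to prove that
\begin{equation}\label{eq:goal}
\Big\|\prod_{v\in T^\circ}(1-\operatorname{ev}_v)f(r)\Big\|\le C^k\prod_{v\in T^\circ}r_v\qquad\text{for all }r\in(0,1]^{T^\circ}.
\end{equation}
Fix $r$, and set
\[
\epsilon=\tfrac1{48},\qquad\ell_v=\sum_{u\preceq v}g_u/g_v,\qquad\Sigma=\{v\in T^\circ: r_v\ell_v\le\epsilon\}.
\]

We first show that the coordinates outside $\Sigma$ are not too small. We have
\[
\ell_v=1+\sum_{u^+=v}r_u\ell_u\le\prod_{u^+=v}(1+r_u\ell_u),
\]
so $\prod_{v\in T^\circ}\ell_v/(1+r_v\ell_v)\le1$. The quantity $(2/\epsilon)\,\ell_v/(1+r_v\ell_v)$ is at least $1$ for $v\in\Sigma$, and at least $1/r_v$ for $v\notin\Sigma$. Hence
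\begin{equation}\label{eq:notsmall}
\prod_{v\notin\Sigma}r_v^{-1}\le(2/\epsilon)^k.
\end{equation}

Now let $\Sigma\subset W\subset T^\circ$. Cutting the edge from $v$ to $v^+$ for each $v\in W$ divides the nodes into \emph{blocks}. For $v\in W$, let $b_v=\sum g_u/g_v$, summed over the block whose top node is $v$. Then $1\le b_v\le\ell_v$. Also $b_v$ is at most the size of its block, so $\prod_{v\in W}b_v\le2^k$. Consider the polydisc
\[
\mathbb{D}_W:\qquad|z_v|\le2\epsilon/b_v\quad(v\in W),\qquad z_v=r_v\quad(v\notin W).
\]
We claim that its points with nonzero coordinates give straight configurations.

For such a point and $v\in W$, we have
\begin{equation}\label{eq:cluster}
\sum_{u\preceq v}|g_u|\le4\epsilon\,|g_{v^+}|.
\end{equation}
Indeed, each node has at most two children. So, by induction from the leaves, the left side is at most $(1+8\epsilon)b_v|g_v|\le(1+8\epsilon)\,2\epsilon\,|g_{v^+}|$.

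Given leaves $i<j$, let $v$ be their lowest common ancestor. The gaps between $i$ and $j$ that lie in the block of $v$ are positive multiples of $g_v$. Let $\Lambda\ge|g_v|$ be their total modulus. Every other gap between $i$ and $j$ lies in a subtree below some $w\in W$, with $w^+\preceq v$ in the block of $v$. At most two of these subtrees contain $i$ or $j$. For each of the rest, the gap $w^+$ lies between $i$ and $j$. By \eqref{eq:cluster}, these other gaps have total modulus at most $8\epsilon|g_v|+8\epsilon\Lambda\le\Lambda/3$. So $|p_j-p_i|\ge2\Lambda/3$, while the sum in \eqref{eq:straight} is at most $4\Lambda/3$. This proves the claim.

It follows that $|P_{ij}|\ge\frac12$ on $\mathbb{D}_W$, so $f$ is holomorphic there. On the distinguished boundary, $\prod_v|z_v|^{-1}\le C^k$, by \eqref{eq:notsmall} and the bound on $\prod b_v$. Lemma \ref{lem:integrand} and the maximum principle give $\|f\|\le C^k$ on all of $\mathbb{D}_W$. For $v\in\Sigma$ we have $r_v\le\epsilon/b_v$, so the Schwarz lemma in these variables gives
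\[
\Big\|\prod_{v\in W\setminus\Sigma}\operatorname{ev}_v\prod_{v\in\Sigma}(1-\operatorname{ev}_v)f(r)\Big\|\le C^k\prod_{v\in\Sigma}\frac{r_vb_v}{\epsilon}\le C^k\prod_{v\in\Sigma}r_v.
\]
The expression in \eqref{eq:goal} is a signed sum of these terms over at most $2^k$ sets $W$. One more application of \eqref{eq:notsmall} gives \eqref{eq:goal}.
\end{proof}

\section{Convergence for the KZ associators}\label{sec:KZ}

Throughout this section $t\in\{0,1\}$, and $\pi$ is a Poisson structure over $R$.

\subsection{The unimodular case}

\begin{proposition}\label{prop:ext}
Suppose that $\pi$ is unimodular, and let $\sA=\sA_t(\pi)$. Then
\[
\Ext_{\sA\otimes\sA^{\rm op}}(\hR,\hR)\cong E\otimes_R\hR
\]
for a graded $R$-algebra $E$ that is free of finite rank.
\end{proposition}

\begin{proof}
Let $M$ be the exterior algebra on generators $\eta_1,\dots,\eta_n$ of degree $-1$ and weight $1$, and let $B=\End(M)$. Then $\sT\otimes B\otimes\hR$ is an $A_\infty$-algebra, with operations induced by $d_\pi$ and $m^\kappa$. Each of its weight spaces has finite rank. For $\delta\in\bC^\times$, the element
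\[
\alpha_0=\delta\sum_ax_a\otimes\partial/\partial\eta_a
\]
has degree $1$ and weight $0$. It solves the Maurer--Cartan equation modulo $\fm$, since $m_k^\kappa$ vanishes on functions for $k\ge3$, for degree reasons. Any product of $n+1$ of the $\partial/\partial\eta_a$ is zero. So all the series below make sense $\fm$-adically for $\alpha\equiv\alpha_0$.

\emph{Step 1: the twisted algebra.} Let $\alpha\equiv\alpha_0$ be a Maurer--Cartan element of weight zero over $\hR$. We claim that the cohomology algebra of $\sT\otimes B\otimes\hR$, twisted by $\alpha$, is $\Ext_{\sA\otimes\sA^{\rm op}}(\hR,\hR)$.

The morphism of Proposition \ref{prop:model} sends $\alpha$ to a Maurer--Cartan element $\beta\in C(\sA)\otimes B$. We have $\beta\equiv\alpha_0$, because the higher Taylor components vanish on functions for degree reasons. The induced morphism of twisted algebras is a quasi-isomorphism: filtering by powers of $\fm$ and by the degree in $B$ reduces this to the HKR theorem.

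The components of $\beta$ are maps $\sA^{\otimes p}\to\sA\otimes B$. The Maurer--Cartan equation says that they make $N=M\otimes\sA$ a complex of free right $\sA$-modules with a commuting left $A_\infty$-action of $\sA$, which deforms left multiplication. The twisted algebra $C(\sA)\otimes B$ is the algebra of right-linear $A_\infty$-endomorphisms of $N$. It therefore computes the self-extensions of $N$ as a bimodule. Modulo $\fm$, the complex $N$ is the Koszul resolution of $\bC$. So its cohomology is $\hR$, in degree and weight zero, and $N$ is quasi-isomorphic to the augmentation bimodule. This proves the claim.

\emph{Step 2: convergence of the operations.} Take inputs $a_i\otimes b_i$, where the $a_i$ are monomials and the $b_i$ are matrix units in the monomial basis of $M$, with $b_1\cdots b_k\ne0$. The length of a monomial is its weight plus twice its degree. So if $a_i\otimes b_i$ has degree $1$ and weight $0$, then $d_i-2$ is minus the weight plus twice the degree of $b_i$; that is, it is the amount by which $b_i$ raises the exterior degree on $M$. Sums of consecutive such amounts lie in $[-n,n]$.

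Hence \eqref{eq:balanced} holds, with $D$ depending only on $n$, provided that all but at most two inputs have degree $1$ and weight $0$ and the others have weights in $[-2n,0]$. Theorem \ref{thm:bound} now shows that the Maurer--Cartan equation, and the twisted differential and product in these weights, are given by convergent power series in $\alpha$ on a ball about zero. Choose $\delta$ so that $\alpha_0$ lies in this ball.

\emph{Step 3: a convergent solution.} Apply Step 1 with $R=\bC$. The cohomology twisted by $\alpha_0$ is an exterior algebra on $2n$ generators of degree $1$ and weight $-1$. Its degree two part has no elements of weight zero. So there are no obstructions, and $\alpha_0$ extends to a Maurer--Cartan element over $\hR$. By Step 2 and Artin's theorem, it extends to one over $R$. Let $E$ be the corresponding twisted cohomology over $R$, in weights $-2n,\dots,0$. Since $\hR$ is faithfully flat over $R$, Step 1 shows that $E$ has the required properties.
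\end{proof}

\subsection{Removing unimodularity}

The linear vector field $\Delta\pi$ preserves $\pi$ and has zero divergence. Adjoin a variable $x_0$. For a suitable choice of sign in $Z=\pm\Delta\pi$, the bivector
\[
\tilde\pi=\pi+Z\wedge x_0\partial_{x_0}
\]
is a unimodular Poisson structure on $\bC^{n+1}$.

\begin{lemma}\label{lem:modular}
The algebra $\sA_t(\pi)$ is a retract of $\sA_t(\tilde\pi)$.
\end{lemma}

\begin{proof}
The algebra $\sA_t(\tilde\pi)$ is graded by the degree in $x_0$, so its degree zero part is a retract. We must show that this part is equivalent to $\sA_t(\pi)$.

The quantization $\sA_t$ is defined by an $L_\infty$-morphism $\cU$, the composite of Kontsevich's morphism with a flow of graph cocycles. It is given by graphs, so it extends to power series and is equivariant for affine vector fields. Its higher components vanish when one argument is a linear vector field. For Kontsevich's morphism this is \cite[Section 7]{K03}, and for graph cocycles it holds because all vertices are at least trivalent.

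Put $u=x_0-1$. For a parameter $s$, set
\[
v_s=(1+su)\partial_u,\qquad\pi_s=\pi+Z\wedge v_s.
\]
Let $\star_s$ be the product that $\cU$ assigns to $\pi_s$. It preserves the subspace of polynomials independent of $u$. On this subspace, $\star_1$ is the degree zero part of $\sA_t(\tilde\pi)$. The product $\star_0$ there is that of $\sA_t(\pi)$, since $\partial_u$ has nothing to act on.

Solve $[v_s,Y_s]=u\partial_u$ for a vector field $Y_s\in u^2\bC[s][\![u]\!]\partial_u$. Then $\partial_s\pi_s=-[Y_s,\pi_s]$. Hence $\partial_s\star_s=-[D_s,\star_s]$, where
\[
D_s=\sum_{j\ge0}\tfrac1{j!}\,\cU_{j+1}(Y_s,\pi_s,\dots,\pi_s).
\]
Since $v_s$ is affine and preserves $\pi_s$, we obtain
\[
[v_s,D_s]=\sum_{j\ge0}\tfrac1{j!}\,\cU_{j+1}(u\partial_u,\pi_s,\dots,\pi_s)=u\partial_u.
\]
It follows that $D_s$ preserves the kernel of $v_s$, which consists of the functions independent of $u$. On this kernel, $D_s$ preserves weight, vanishes modulo $\fm$, and is polynomial in $s$ modulo each power of $\fm$. Integrating it from $s=0$ to $s=1$ gives the equivalence.
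\end{proof}

\begin{proposition}\label{prop:KZconv}
The deformations $\sA_0(\pi)$ and $\sA_1(\pi)$ are convergent for every Poisson structure $\pi$ over $R$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:modular}, $\sA_t(\pi)$ is a retract of $\sA_t(\tilde\pi)\otimes\sA_t(\tilde\pi)^{\rm op}$. Apply Proposition \ref{prop:ext} to $\tilde\pi$, and then Lemma \ref{lem:retract}.
\end{proof}

\section{Kontsevich's conjecture}\label{sec:final}

We now pass from $t=0,1$ to $t=\frac12$. Let $R$ be the analytic local ring of $\cP$ at zero, let $\pi$ be the tautological Poisson structure, and let $I$ be the ideal of $\cP$.

\subsection{Formal changes of the Poisson structure}

Consider formal automorphisms of $(\sL,0)$ that are tangent to the identity. Terms of degree $j+1$, in such an automorphism or in a vector field, are said to have \emph{order} $j$.

Let $\mathfrak{n}$ be the space of formal vector fields $y\mapsto h(y)\cdot y+Y(y)$, where $h\colon\sL\to\mathfrak{gl}_n$ vanishes at zero and $Y$ has coefficients in $I$. Let $\mathfrak{h}$ be the sum of $\mathfrak{n}$ and the $\GL_n$-equivariant vector fields of positive order that preserve $I$. These are complete Lie algebras, positively graded by order. Moreover $\mathfrak{n}$ is an ideal in $\mathfrak{h}$, because $[X,h\cdot y]=(Xh)\cdot y$ for equivariant $X$. The flows $\varphi_{s,t}$ lie in $\exp\mathfrak{h}$. Put $\sN=\exp\mathfrak{n}$.

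\begin{lemma}\label{lem:N}
An automorphism $\nu$ tangent to the identity lies in $\sN$ if and only if $\nu(y)\equiv h(y)\cdot y$ modulo $I$, for a formal map $h\colon\sL\to\GL_n$ with $h(0)=1$.
\end{lemma}

\begin{proof}
Flows of elements of $\mathfrak{n}$ have this form. Conversely, suppose that $h=1+h_j+\cdots$ with $h_j$ homogeneous of degree $j$. Composing $\nu$ with the flow of $-h_j(y)\cdot y$ increases $j$. In the limit, $\nu$ is the identity modulo $I$. Its leading term then lies in $\mathfrak{n}$, so we can remove its terms one order at a time in the same way.
\end{proof}

\begin{lemma}\label{lem:psi}
The coset $\sN\varphi_{1,0}$ contains a convergent automorphism $\psi$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:KZconv}, $\sA_0(\pi)$ and $\sA_1(\pi)$ have presentations with holomorphic coefficients $c_0(\pi)$ and $c_1(\pi)$. Consider the analytic equations
\[
[\psi,\psi]=0,\qquad c_1(\psi)=h\cdot c_0(\pi),
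\]
in unknowns $\psi\in\sL\otimes\fm$ and $h\equiv1$ in $\GL_n(R)$. Since $\sA_0(\pi)=\sA_1(\varphi_{1,0}\pi)$, they have a formal solution with $\psi=\varphi_{1,0}\pi$. Artin's theorem gives a convergent solution with $\psi\equiv\pi$ modulo $\fm^2$. Lift it to a convergent automorphism of $\sL$ tangent to the identity.

The deformations $\sA_1(\psi\pi)$ and $\sA_1(\varphi_{1,0}\pi)$ are equivalent. By the formality theorem and the equivariance of the flows, $\psi\pi$ and $\varphi_{1,0}\pi$ differ by an element of $\GL_n(\hR)$ congruent to $1$. Now apply Lemma \ref{lem:N}.
\end{proof}

\subsection{Birkhoff factorization}

\begin{proposition}\label{prop:birkhoff}
The coset $\sN\varphi_{0,1/2}$ contains a convergent automorphism.
\end{proposition}

\begin{proof}
For an automorphism $g$, put $g^{(\mu)}(y)=\mu^{-1}g(\mu y)$. This multiplies the terms of order $j$ by $\mu^j$. Introduce a variable $\zeta$, and set
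\[
t=\frac{\zeta}{1+\zeta},\qquad\mu=\frac1{t(1-t)}=\frac{(1+\zeta)^2}{\zeta}.
\]
For any $g\in\exp\mathfrak{h}$ there is a unique factorization
\begin{equation}\label{eq:birk}
g^{(\mu)}=G_-(\zeta)\circ G_+(\zeta)
\end{equation}
in $\exp\mathfrak{h}$, such that $G_\pm$ has coefficients in $\bC[\zeta^{\pm1}]$ and $G_\pm(-1)=\mathrm{id}$. This follows by induction on the order, since the Laurent polynomials vanishing at $-1$ are the direct sum of $(1+\zeta)\bC[\zeta]$ and $(1+\zeta^{-1})\bC[\zeta^{-1}]$. The same holds in $\exp(\mathfrak{h}/\mathfrak{n})$. Hence $G_+$ modulo $\sN$ depends only on $g$ modulo $\sN$.

For $g=\varphi_{1,0}$, we claim that
\[
G_+=\varphi_{t,0}^{(\mu)},\qquad G_-=\varphi_{1,t}^{(\mu)}.
\]
By \eqref{eq:flow}, the coefficients of order $j$ in $\varphi_{t,0}$ are iterated integrals from $0$ to $t$ of the forms $(s(1-s))^{j_a-1}ds$, with $\sum_a j_a=j$. So they are combinations of the powers $t^i$ with $j\le i<2j$. For such $i$,
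\[
\mu^jt^i=\zeta^{i-j}(1+\zeta)^{2j-i}
\]
is a polynomial in $\zeta$ vanishing at $-1$. The symmetry $t\leftrightarrow1-t$, $\zeta\leftrightarrow\zeta^{-1}$ gives the corresponding statement for $\varphi_{1,t}$, and the claim follows. In particular, $G_+(1)^{-1}=\varphi_{0,1/2}^{(4)}$.

It remains to show that $G_+(1)^{-1}$ converges when $g$ is the convergent map $\psi$ of Lemma \ref{lem:psi}. Let $\mathcal{W}$ be the Banach algebra of absolutely convergent Fourier series on $|\zeta|=1$. Let $\mathcal{W}_{\ge0}$ and $\mathcal{W}_{>0}$ be the subspaces with the indicated powers of $\zeta$, and let $\Pi$ be the projection onto $\mathcal{W}_{>0}$. The map
\[
\mathcal{W}_{\ge0}\otimes\sL\longrightarrow(\mathcal{W}_{>0}\otimes\sL)\oplus\sL,\qquad u\longmapsto\big(\Pi\,\psi^{(\mu)}(u),\,u(-1)\big),
\]
is holomorphic near zero. Its derivative $u\mapsto(\Pi u,u(-1))$ is invertible. By the inverse function theorem, the preimage of $(0,y)$ is a holomorphic function of $y$. By \eqref{eq:birk}, $u=G_+(\zeta)^{-1}(y)$ is a formal preimage of $(0,y)$, so it is the Taylor series of that function. Evaluating at $\zeta=1$ and undoing the dilation by $4$ proves the proposition.
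\end{proof}

\begin{theorem}\label{thm:main}
The canonical quantization $\sA(\pi)$ of the tautological Poisson structure is convergent. Consequently, the canonical quantization of every quadratic Poisson bivector $\sigma$ is gauge equivalent to a convergent star product.
\end{theorem}

\begin{proof}
Let $\chi$ be the convergent automorphism of Proposition \ref{prop:birkhoff}. By Lemma \ref{lem:N}, the deformation $\sA(\pi)=\sA_0(\varphi_{0,1/2}\pi)$ is equivalent to $\sA_0(\chi\pi)$. The latter has the holomorphic coefficients $c(\pi)=c_0(\chi\pi)$.

Now substitute $\pi=\hbar\sigma$, and let $\sA'$ be the $\bC\{\hbar\}$-algebra with coefficients $c(\hbar\sigma)$. Its weightwise completion is equivalent to $\sA(\hbar\sigma)$. So each weight space of $\sA'$ is free, and the ordered monomials form a basis by Nakayama's lemma. This basis identifies $\sA'$ with $\sS\otimes\bC\{\hbar\}$, equipped with a convergent star product that is gauge equivalent to the canonical one.
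\end{proof}

\subsection{Consequences}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The completion of $c$ is Kontsevich's isomorphism between the completions of $\cP$ and $\cQ$, followed by a map $y\mapsto h(y)\cdot y$ with $h(0)=1$. The latter is the identity on the tangent space, so it is an automorphism. Hence $c$ is an isomorphism of analytic germs.

By \cite{LP} (see also \cite[Section 7]{MPS}), the algebra with coefficients $c(\hbar\sigma_\lambda)$ is isomorphic to $\sA_q$ over $\bC[\![\hbar]\!]$. By Artin's theorem, it is so over $\bC\{\hbar\}$. Since $\cP$ is a cone, for small $\hbar\ne0$ we obtain
\[
(\cQ,\sA_q)\cong(\cP,\hbar\sigma_\lambda)\cong(\cP,\sigma_\lambda).
\]

For general $\hbar$, let $Y$ be the Zariski closure of the curve $\hbar\mapsto q$, which is irreducible. For each $j$, consider the set of $q\in Y$ for which the $j$th infinitesimal neighbourhoods of $\sA_q\in\cQ$ and $\sigma_\lambda\in\cP$ are isomorphic. This set is constructible, and it is dense by the previous paragraph. So it contains the points of the curve for all $\hbar$ outside a discrete set. For all but countably many $\hbar$, these neighbourhoods are therefore isomorphic for every $j$. The isomorphisms form torsors under algebraic groups, so they can be chosen compatibly. The resulting formal isomorphism gives an analytic one by Artin's theorem.
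\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Gamma$ be the finite group, and let $c_{\rm K}\in\sL[\![\hbar]\!]$ be the coefficients of Kontsevich's relations. They are $\Gamma$-invariant. By Theorem \ref{thm:main}, $c_{\rm K}=h\cdot c'$, where $c'$ is convergent and $h\equiv1$ is formal. The condition that $h\cdot c'$ be $\Gamma$-invariant is analytic in $h$. So by Artin's theorem we may assume that $c'$ is itself invariant.

The elements $h\equiv1$ with $c_{\rm K}=h\cdot c'$ form a torsor under a pro-unipotent group, and $\Gamma$ acts on it by conjugation. As $\Gamma$ is finite, there is a fixed point $h$. It is a scalar by Schur's lemma, and scalars act trivially on $\sL$. Hence $c_{\rm K}=c'$ is convergent.
\end{proof}

\end{document}
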